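\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gp}{\mathfrak{p}}
\DeclareMathOperator{\kdim}{kdim}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Asc}{Asc}

\begin{document}

\title[Rigidity in arbitrary entropy rank]{Rigidity of commuting automorphisms in arbitrary entropy rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A35, 37A15}
\keywords{Rigidity, commuting automorphisms, invariant measures, entropy}

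\begin{abstract}
Let $\Z^d$ act by automorphisms on a compact abelian group whose dual module has Krull dimension at most $k<d$. We prove that every mixing invariant measure is invariant under a closed subgroup modulo which all rank $k$ subactions have zero entropy. The group may be connected and infinite-dimensional, and the action need not be expansive. We deduce a sharp dimension condition under which all measurable equivariant maps are affine. We also show that, for all mixing zero-entropy algebraic actions, the dual module graded by Krull dimension is an invariant of measurable conjugacy.
\end{abstract}

\maketitle

\section{Introduction}

A single ergodic automorphism of a compact abelian group has many invariant measures and many measurable symmetries. For zero-entropy actions of several commuting automorphisms both are expected to be scarce. Bhattacharya \cite{B3} proved that measurable equivariant maps between two such $\Z^d$-actions are affine, provided that every subaction of rank less than $d$, on both sides, has completely positive entropy. We prove a theorem on invariant measures which contains this result, and which also applies when the hypothesis on subactions fails.

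We first fix terminology. An \emph{algebraic $\Z^d$-action} $(X,\alpha)$ is an action by continuous automorphisms of a compact metrizable abelian group. It carries the Haar measure $\lambda_X$ unless another measure is named. Equivariance of a measurable map is understood almost everywhere, and factor maps and conjugacies preserve measure. A map is \emph{affine} if it agrees almost everywhere with a continuous homomorphism plus a constant.

The dual group $M=\widehat X$ is a module over $R_d=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$. For a non-zero element $a$ of an $R_d$-module, let $\kdim(a)$ be the Krull dimension of $R_d/\ann(a)$, and put $\kdim(0)=-1$. Set
\[
M_k=\{a\in M:\kdim(a)\le k\},\qquad X^{(k)}=M_{k-1}^{\perp}\subset X .
\]
We say that $\alpha$ has \emph{Krull dimension at most $k$} if $M=M_k$. For a mixing action and $k<d$, this means that all subactions of rank $k+1$ have zero entropy, that is, the entropy rank is at most $k$ (Lemma \ref{det}). In particular, every mixing zero-entropy action has Krull dimension at most $d-1$.

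Our results are the following.

\begin{theorem}\label{measure}
Let $1\le k<d$, and let $(Y,\beta)$ be an algebraic $\Z^d$-action of Krull dimension at most $k$. Let $\nu$ be a mixing $\beta$-invariant probability measure, and let $S\subset Y$ be the group of translations preserving $\nu$. Then every rank $k$ subaction has zero entropy on $Y/S$ with respect to the image of $\nu$.
\end{theorem}

\begin{theorem}\label{maps}
Let $k$ and $(Y,\beta)$ be as above, let $(X,\alpha)$ be any mixing algebraic $\Z^d$-action, and let $f:X\to Y$ be measurable and equivariant. Then there is a continuous equivariant homomorphism $\psi:X^{(k)}\to Y$ such that for every $h\in X^{(k)}$,
\[
f(x+h)=f(x)+\psi(h)\quad\text{for almost every }x .
\]
In particular, $f$ is affine if $\kdim(R_d/\gp)\ge k$ for every prime $\gp$ associated with $\widehat X$. This holds if just one rank $k$ subaction of $\alpha$ has completely positive entropy.
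\end{theorem}

\begin{theorem}\label{conj}
Let $(X,\alpha)$ and $(Y,\beta)$ be mixing zero-entropy algebraic $\Z^d$-actions with dual modules $M$ and $N$.
\begin{enumerate}
\item If $\beta$ is a measurable factor of $\alpha$, then $N_k/N_{k-1}$ embeds in $M_k/M_{k-1}$ for every $k$, and every prime associated with $N$ is associated with $M$.
\item If $\alpha$ and $\beta$ are measurably conjugate, then $M_k/M_{k-1}\cong N_k/N_{k-1}$ for every $k$, and $M$ and $N$ have the same associated primes.
\end{enumerate}
\end{theorem}

The actions considered in \cite{B3} are mixing, since each non-zero element of $\Z^d$ acts ergodically. So Theorem \ref{maps} with $k=d-1$ contains the main theorem of \cite{B3}. Its dimension condition is sharp for every $2\le k<d$, by the construction of \cite{B1,BS} which we recall at the end of the paper. Earlier cases of isomorphism rigidity are in \cite{BS,E,EL,EW,KKS,KS}; see also \cite{B2}.

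Theorem \ref{measure} continues the work of Rudolph \cite{R} and of Katok and Spatzier \cite{KSp}. Tori and solenoids, where $k=1$, are treated by Einsiedler and Lindenstrauss \cite{EL}, and zero-dimensional groups are studied by Einsiedler \cite{E}. For connected groups with $k\ge2$, the only earlier result we know is that of Einsiedler and Ward \cite{EW}. It concerns $\Z^3$-actions annihilated by a monic expanding polynomial in $u_3$ and by a polynomial in $u_1,u_2$ with a special triangular Newton polygon. In their settings \cite{EL} and \cite{EW} need only ergodicity and total ergodicity of the measure, respectively.

Two questions remain open. We do not know whether ergodicity suffices in Theorem \ref{measure} for connected groups, in the form proved in \cite{EL}. Nor do we settle the question, recorded in \cite{B3,EW}, whether all equivariant maps between mixing zero-entropy actions on connected groups are affine. Theorem \ref{maps} leaves out the case where $X$ has a non-trivial algebraic factor of smaller Krull dimension than $Y$.

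For the proof, we regard a character with non-zero mean as a random solution of two linear recurrences. We blur it with an independent Gaussian solution. We then enlarge the region in which it is observed while reducing the blur, and show that each step reveals very little information. Averaging along the directions in which a perturbation neither grows nor decays is the idea of \cite{KSp}. Our treatment of torsion is close to the arguments with critical directions in \cite{E,EW}. The blurring takes the place of conditional measures on Lyapunov foliations. It is needed because, for $k\ge2$, there may be a continuum of Lyapunov exponents.

\section{Background}

We write $\T=\R/\Z$ and $\e(t)=e^{2\pi it}$. Characters take values in $\T$. The set of primes associated with a module $M$ is denoted by $\Asc(M)$. For a subgroup $\Lambda\subset\Z^d$, let $R_\Lambda\subset R_d$ be its group ring, and let $\kdim_\Lambda(a)$ be $\kdim(a)$ computed over $R_\Lambda$.

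The Krull dimension of a finitely generated domain is the transcendence degree of its field of fractions, increased by one in characteristic zero. Every minimal prime of a subring is the contraction of a prime. Hence
\begin{equation}\label{sub}
\kdim_\Lambda(a)\le\kdim(a).
\end{equation}
If $\kdim(a)\ge k$ and $k\le d$, then $\kdim_\Lambda(a)\ge k$ for some $\Lambda$ of rank $k$. To see this, take a prime $\gp\supset\ann(a)$ with $\kdim(R_d/\gp)\ge k$, and choose $k$ of the variables $u_i$ of which as many as possible are algebraically independent modulo $\gp$. Note also that a prime $\gp$ is non-principal exactly when $\kdim(R_d/\gp)<d$.

The next lemma is contained in \cite[Section 6]{LSW}; see also \cite[Sections 19 and 20]{S}.

\begin{lemma}\label{pinsker}
Let $(X,\alpha)$ be an algebraic $\Z^d$-action with dual module $M$. The elements $a\in M$ for which the action dual to $R_da$ has zero topological entropy form a submodule, and they generate the Pinsker algebra of $\lambda_X$. This submodule contains $M_{d-1}$, and equals $M_{d-1}$ if $\alpha$ is mixing.
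\end{lemma}

Given a measure-preserving $\Z^d$-action, we call a function \emph{$k$-deterministic} if it is measurable with respect to the Pinsker algebra of every rank $k$ subaction.

\begin{lemma}\label{det}
Let $1\le k\le d$. Every $a\in M_{k-1}$ is $k$-deterministic for every $\alpha$-invariant measure. If $\alpha$ is mixing, then the $k$-deterministic functions for $\lambda_X$ are exactly the $X^{(k)}$-invariant ones.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{sub}, Lemma \ref{pinsker} and the variational principle. Let $\alpha$ be mixing, and let $a$ occur in the Fourier series of a bounded $k$-deterministic function. By Lemma \ref{pinsker}, $\kdim_\Lambda(a)<k$ for every $\Lambda$ of rank $k$. Hence $a\in M_{k-1}$.
\end{proof}

We denote Shannon entropy by $H$ and mutual information by $I$. We use the chain rule, the data processing inequality and Fano's inequality \cite{CT}. We also need the standard bound for a Gaussian channel. If $G$ is a standard Gaussian vector independent of $(y,W,Z)$, then for every measurable $\Psi$,
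\begin{equation}\label{channel}
I(y;W+G\mid Z)\le\tfrac12\,\E|W-\Psi(Z)|^2 .
\end{equation}
Indeed, the left side is at most $I(W;W+G\mid Z)$. This is at most the mean relative entropy of the standard Gaussian centred at $W$ with respect to the one centred at $\Psi(Z)$.

\section{Relations along a generic plane}

In Sections 3 to 5 we fix $d\ge2$ and non-zero $p,q\in R_d$ with no common non-unit factor. Put $\ga=(p,q)$, so that $\kdim(R_d/\ga)\le d-1$. The ring $R_d$ acts on functions on $\Z^d$ by $(u^mv)_n=v_{n+m}$. A \emph{solution} is a function annihilated by $\ga$. Equivalently, it is a homomorphism $u^n\mapsto v_n$ defined on the additive group $R_d/\ga$. By \eqref{sub},
\begin{equation}\label{elim}
\ga\cap R_\Lambda\ne\{0\}\quad\text{for every $\Lambda$ of rank $d-1$.}
\end{equation}

For $\chi\in\R^d$ and $g\in R_d$, let $\deg_\chi g$ be the maximum of $\chi\cdot n$ over the exponents $n$ of $g$, with $\deg_\chi0=-\infty$. Let $V\subset(\C^*)^d$ be the zero set of $\ga$, which has complex dimension at most $d-2$. Put
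\[
V_\chi=\{z\in V:\log|z|\in\R_{>0}\,\chi\},\qquad \log|z|=(\log|z_j|)_j .
\]
We call a two-dimensional subspace $P\subset\R^d$ \emph{good} if every non-zero $\chi\in P$ has the following properties.
\begin{enumerate}
\item[(A)] $b-g\in\ga$ for some integer $b\ge1$ and some $g$ with $\deg_\chi g<0$.
\item[(B)] $1-u^h-g\in\ga$ for some $h\in\Z^d\setminus P^\perp$ and some $g$ with $\deg_\chi g<\min(0,\chi\cdot h)$.
\item[(C)] $V_\chi$ is covered by countably many sets of two kinds: $C^1$ manifolds of real dimension less than $d-2$, and sets $\{\exp\zeta:\zeta\in\C^d,\ \tau\cdot\zeta=ic\}$ with $c\in\R$, $0\ne\tau\in\R^d$ and $\tau\cdot\chi=0$.
\end{enumerate}

\begin{lemma}\label{good}
The good planes contain an open dense subset of the Grassmannian.
\end{lemma}

\begin{proof}
For almost every plane $P$ we have $P^\perp\cap\Z^d=0$, and $\Gamma=\chi^\perp\cap\Z^d$ has rank at most one for every non-zero $\chi\in P$. We prove (A) and (B) for such $P$. The inequalities are strict and the unit circle of $P$ is compact, so (A) and (B) then hold for all nearby planes too.

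Choose $\Lambda$ of rank $d-1$ with $\Lambda\cap\Gamma=0$. A non-zero element of $\ga\cap R_\Lambda$ has a single term of highest $\chi$-degree. This gives (A).

Let $\prec$ be a translation-invariant total order on $\Z^d$. We claim that in $R_d/\ga$ the element $1$ is an integer combination of the $u^n$ with $n\prec0$. If not, we can choose the values of a $\T$-valued solution on a cube in increasing order, and at each site there are two admissible values at distance at least $1/3$. Then the action dual to $R_d/\ga$ has positive entropy, contrary to Lemma \ref{pinsker}.

Let $\mathfrak b\subset R_\Gamma$ be the ideal of elements congruent modulo $\ga$ to some $g$ with $\deg_\chi g<0$. If $\Gamma=0$, the claim gives $1-g\in\ga$ for such a $g$. Then $(1-u^h)(1-g^r)$ has the form required in (B) for any $h\ne0$ and large $r$. If $\Gamma=\Z h_0$, apply the claim to the two orders refining $\chi$. It shows that $u^{h_0}$ and $u^{-h_0}$ are integral modulo $\mathfrak b$. By (A), $\mathfrak b$ contains a positive integer. So $R_\Gamma/\mathfrak b$ is finite, and $1-u^h\in\mathfrak b$ for some non-zero $h\in\Gamma$. This proves (B).

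For (C), consider the map $\rho(z)=\log|z|\big/\big|\log|z|\big|$ from $\{z\in V:\log|z|\neq0\}$ to the sphere. It is definable in the o-minimal structure $\R_{\exp}$. Hence its domain is a finite union of definable $C^1$ manifolds $W$, each inside or disjoint from the smooth locus of $V$, on which $\rho$ is $C^1$ of constant rank $r=\dim\rho(W)$; see \cite{DM}. If $r\le d-3$, the planes meeting $\rho(W)$ form a definable set of dimension at most $2d-5$. This set is nowhere dense in the Grassmannian, and we discard its closure.

If $r\ge d-2$, the fibres of $\rho|_W$ have dimension less than $d-2$, unless $\dim W=2d-4$ and $r=d-2$. In that case the tangent spaces of $W$ are complex, and locally $\rho$ maps $W$ into a hypersurface of the sphere. Let $\tau\perp\chi$ be normal to this hypersurface at $\chi$. At the points of the fibre over $\chi$, the real part of the form $\tau\cdot d\log z$ vanishes on the tangent space of $W$. The form is complex linear, so it vanishes there itself. Thus $\tau\cdot\log z$ is locally constant on the fibre, and its real part is zero.
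\end{proof}

Now fix a rational good plane $P$ and a non-zero rational $\chi_*\in P$. Conditions (A)--(C) do not depend on the basis of $\Z^d$, if $\chi$ is viewed as a linear functional. So we may assume that $P=\R^2\times\{0\}$ and that $\chi_*$ is a multiple of the second coordinate. We write $n=(m,l)\in\Z^2\times\Z^{d-2}$ and $\bar n=m$, and we call $\{m\}\times\Z^{d-2}$ the \emph{column} over $m$. For $d=2$ the columns and the torus $\T^{d-2}$ are single points.

Let $\mathcal G(m)\subset R_d/\ga$ be the group generated by the $u^n$ with $|\bar n|<|m|$. The next proof follows the compactness argument of Bieri and Strebel \cite{BSt}.

\begin{lemma}\label{walls}
There are $b,r_0\ge1$ and a finite set $\mathcal H\subset\Z^d$, with $\bar h\ne0$ for $h\in\mathcal H$, such that the following hold.
\begin{enumerate}
\item $bu^m\in\mathcal G(m)$ whenever $|m|>r_0$.
\item Let $j_0\ge1$, and let $|m|$ be sufficiently large. Then either $u^m\in\mathcal G(m)$, or there is $h\in\mathcal H$ with $|m\cdot\bar h|\le|\bar h|^2/2$ and $u^{m+jh}-u^m\in\mathcal G(m)$ for $1\le j\le j_0$.
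\end{enumerate}
\end{lemma}

\begin{proof}
Finitely many relations (A) and (B) serve all unit vectors in $P$, with a uniform margin in the inequalities. Take $\chi=m/|m|$. For bounded $m'$ we have $|m+m'|=|m|+\chi\cdot m'+O(1/|m|)$. Multiplying (A) by $u^m$ gives (1), with $b$ a common multiple of the integers that occur.

Multiplying (B) by $u^m$ and by $u^{m-h}$ gives $u^m-u^{m\pm h}\in\mathcal G(m)$. If one of $|m\pm\bar h|$ is less than $|m|$, then $u^m\in\mathcal G(m)$. Otherwise $|m\cdot\bar h|\le|\bar h|^2/2$, so $\chi\cdot h=O(1/|m|)$. We then multiply (B) by $u^{m+jh}$ for $0\le j<j_0$.
\end{proof}

Let $A=\Q[u_3^{\pm1},\dots,u_d^{\pm1}]$ and $F_0=\{m\in\Z^2:|m|\le r_0\}$. By (1), the monomials $u^m$ with $m\in F_0$ generate $\Q\otimes R_d/\ga$ as an $A$-module. This ring is zero or a complete intersection of dimension $d-2$, so it is flat over $A$ by \cite[Theorem 23.1]{M}. Finitely generated projective modules over $A$ are free \cite{Sw}. Hence it has an $A$-basis $g_1,\dots,g_D\in R_d$, where possibly $D=0$. A real or complex solution $w$ is freely determined by its \emph{coordinates} $(g_jw)_{(0,l)}$, for $j\le D$ and $l\in\Z^{d-2}$.

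For $\theta\in\T^{d-2}$, let $E_\theta$ be the space of functions $v:\Z^2\to\C$ for which $v_m\e(\theta\cdot l)$ is a solution. The coordinates at $l=0$ identify $E_\theta$ with $\C^D$. Each $v_m$ is then a linear form whose coefficients are trigonometric polynomials in $\theta$. Since the $u^m$ with $m\in F_0$ are generators,
\begin{equation}\label{local}
|v_m|\le C_r\max_{m'\in m_0+F_0}|v_{m'}|\qquad(v\in E_\theta,\ |m-m_0|\le r),
\end{equation}
uniformly in $\theta$. For the same reason, \eqref{local} holds for the $L^2$ norms of any random real solution that is stationary along the columns.

\section{Estimating a small perturbation}

In this section and the next, $y=(y_n)$ is a stationary mixing random $\T$-valued solution with $\kappa=\E\,\e(y_0)\ne0$. Put
\[
\xi_n=\e(y_n)/\kappa-1,\qquad\gamma(n)=\E\,\xi_n\overline{\xi_0}.
\]
Then $\gamma(n)\to0$ as $n\to\infty$. The letter $C$ denotes constants depending only on $\kappa$ and the data of Section 3. If $D=0$, all real solutions vanish and the estimates of this section are trivial.

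Let $\sigma$ be the spectral measure of $\xi$ on $\T^d$. It gives zero mass to the image of every affine hyperplane $\{\tau\cdot x=c\}$ of $\R^d$. Indeed, the Fourier coefficients of any restriction of $\sigma$ tend to zero. On the other hand, there are arbitrarily large $n\in\Z^d$ arbitrarily close to $\R\tau$, and for these $\e(n\cdot x)$ is nearly constant on a given compact piece of the hyperplane.

The shifts $u^m$, $m\in\Z^2$, act on $E_\theta$. A joint eigenvalue $z\in(\C^*)^2$ satisfies $(z,\e(\theta))\in V$, and $\big|\log|z|\big|\le C$ by \eqref{local}. For a subset $U$ of the unit circle, let $E_\theta(U)$ be the sum of the generalized eigenspaces with $\log|z|\in\R_{>0}U$.

Let $r_1=r_0+2$. For orthonormal $\chi,\chi'\in\R^2$ and $J\ge r_1+4D$, we define the \emph{window} $F$ and its enlargement $F^+$ by
\begin{align*}
F&=\{m\in\Z^2:|m\cdot\chi|\le r_1,\ |m\cdot\chi'|\le J\},\\
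F^+&=\{m\in\Z^2:|m\cdot\chi|\le r_1+1,\ |m\cdot\chi'|\le J+J/(2D)\}.
\end{align*}
Then $F\supset F_0$, and $|F|$ is comparable to $J$. We give $\C^F$ the inner product with norm $\|v\|_F^2=|F|^{-1}\sum_{m\in F}|v_m|^2$. By \eqref{local},
\begin{equation}\label{near}
\sum_{\operatorname{dist}(m,F)\le r}|v_m|^2\le C_r|F|\,\|v\|_F^2\qquad(v\in E_\theta).
\end{equation}

\begin{lemma}\label{sup}
If $U$ lies within distance $1/J$ of $\chi$, then $|v_m|\le C\|v\|_F$ for all $v\in E_\theta(U)$ and $m\in F^+$.
\end{lemma}

\begin{proof}
Suppose for instance that $m\cdot\chi'\le0$. There are at least $J/C$ lattice points $h$ with $|h\cdot\chi|\le1$ and $J/(2D)\le h\cdot\chi'\le J/D$. For these $h$, the eigenvalues of $u^h$ on $E_\theta(U)$ have modulus between $1/C$ and $C$. The Cayley--Hamilton theorem gives $|v_m|^2\le C\sum_{j=1}^D|v_{m+jh}|^2$. The points $m+jh$ lie within distance $C$ of $F$. Now average over $h$ and use \eqref{near}.
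\end{proof}

Let $\Pi^U_\theta$ be the orthogonal projection of $\C^F$ onto $E_\theta(U)|_F$. For $\omega\in\T^2$ put $\e_\omega(m)=\e(\omega\cdot m)$.

\begin{lemma}\label{noise}
Let $\chi$ be a unit vector and $\epsilon>0$. There is a Lebesgue null set $\Theta\subset\T^{d-2}$ with the following property. For every sufficiently large $J$, some closed arc $U$ centred at $\chi$, of positive radius at most $1/J$, satisfies
\[
\int_{\theta\notin\Theta}\|\Pi^U_\theta\e_\omega\|_F^2\,d\sigma(\omega,\theta)\le\epsilon^2 .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the set of arguments of the last $d-2$ coordinates of points on the manifolds of the first kind in (C). For each $\theta$ we have $E_\theta(U)=E_\theta(\{\chi\})$ once $U$ is small. By dominated convergence, it suffices to prove that $\|\Pi^{\{\chi\}}_\theta\e_\omega\|_F\to0$ as $J\to\infty$, for $\sigma$-almost every $(\omega,\theta)$ with $\theta\notin\Theta$.

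For a joint eigenvalue $z$ on $E_\theta(\{\chi\})$, consider the character $\varphi(m)=\e(-\omega\cdot m)z^m/|z^m|$ of $\Z^2$. Suppose that $\varphi(m)=\e(t\chi\cdot m)$ for some real $t$. Then $(\omega,\theta)$ lies in the image of one of the countably many hyperplanes $\tau\cdot x=c/2\pi$ given by (C). These are $\sigma$-null, so we may assume that no $\varphi$ has this form.

Then $\varphi(h)$ does not tend to $1$ as $h\cdot\chi\to0$. Fix a small $\delta>0$. Passing to multiples, we find for each $z$ an $h\in\Z^2$ with
\[
|h\cdot\chi|\le\delta,\qquad|z^h-\e(\omega\cdot h)|\ge\tfrac12 .
\]
For large $J$ we have $F+h\subset F^+$ and $|F\triangle(F+h)|\le C\delta|F|$. The latter follows from equidistribution if $\chi$ has irrational slope, and from $h\cdot\chi=0$ otherwise. Let $v\in E_\theta(\{\chi\})$ and $v'=(u^h-z^h)v$. Lemma \ref{sup} gives
\[
\|v'\|_F\le C\|v\|_F,\qquad|\langle v,\e_\omega\rangle|\le2|\langle v',\e_\omega\rangle|+C\delta\|v\|_F .
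\]
A product of at most $D$ of the operators $u^h-z^h$ annihilates $E_\theta(\{\chi\})$. Iterating, we get $|\langle v,\e_\omega\rangle|\le C\delta\|v\|_F$, and $\delta$ was arbitrary.
\end{proof}

We now construct the perturbations. Fix $0<\eta<1$. Apply Lemma \ref{noise} to every $\chi$ with $\epsilon=\eta^2$, taking $J$ so large that
\begin{equation}\label{long}
|F|\ge\eta^{-2}\,\#\{n:|\gamma(n)|>\eta^2\}.
\end{equation}
Choose distinct unit vectors $\chi_1=(1,0),\chi_2,\dots,\chi_K$, including all those orthogonal to some $\bar h$ with $h\in\mathcal H$. Take them so dense that each cell
\[
U_i=\{\chi:\chi\cdot\chi_i\ge\chi\cdot\chi_j\text{ for all }j\}
\]
of the unit circle lies in one of the arcs just obtained. Let $F_i$ and $\Theta_i$ be the window and the null set of that arc. Let $\Pi_{i,\theta}$ be the projection of $\C^{F_i}$ onto $E_\theta(U_i)|_{F_i}$ if $\theta\notin\Theta_i$, and zero otherwise. Put
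\[
\mu_i=\int\operatorname{rank}\Pi_{i,\theta}\,d\theta,\qquad a_i=\mu_i+1/K .
\]
Each direction lies in at most two cells, so $\sum_ia_i\le2D+1$.

For integers $t\ge0$, let $m_i(t)$ be a lattice point nearest to $t\chi_i$, and put $F_i(t)=F_i+m_i(t)$. Define a Hermitian form on $E_\theta$ by
\[
Q_t(v)=\eta^{-2}\sum_{s=0}^t\sum_{i=1}^Ka_i\,\|u^{m_i(s)}v\|_{F_i}^2 .
\]
In coordinates it is a positive definite matrix $Q_t(\theta)=\overline{Q_t(-\theta)}$ of trigonometric polynomials. Let $w^t$ be the random real solution whose coordinates form a centred stationary Gaussian field on $\Z^{d-2}$ with spectral density $Q_t(\theta)^{-1}$. We take $w^t$ independent of $y$.

Let $\zeta$ be a square integrable random field on the columns over a translate of $F_i$, stationary along the columns. We write $[\zeta]^2$ for the mean of $\E|\zeta_n|^2$ over these columns. Identifying the translate with $F_i$, the Fourier multiplier $\Pi_i=(\Pi_{i,\theta})$ acts on such fields, and $[\Pi_i\zeta]\le[\zeta]$. Lemma \ref{noise} gives $[\Pi_i\xi]\le\eta^2$.

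\begin{prop}\label{estimate}
Let $t$ be sufficiently large, and let $w$ be the restriction of $w^t$ to the columns over $F_i(t+1)$. Put $\phi=(\e(y+w)/\kappa-1)/(2\pi\sqrt{-1})$. Then on these columns
\[
\E w_n^2\le C\eta^2\qquad\text{and}\qquad[\Pi_i\phi-w]\le C\eta^2 ,
\]
where $C$ does not depend on $\eta$.
\end{prop}

\begin{proof}
We drop the index $i$ from $F$, $\Pi$, $\mu$ and $a$. If $Q_t(v)\le1$, then by \eqref{near} the function $\tilde v=u^{m_i(t+1)}v$ satisfies $\|\tilde v\|_F^2\le C\eta^2/a$. So the spectral density of $w$ has rank at most $D$ and norm at most $C\eta^2/a$, with respect to $\|\cdot\|_F$.

We first show that $[w-\Pi w]\to0$ as $t\to\infty$. By dominated convergence it suffices to fix $\theta$ and to show that every limit point of such functions $\tilde v$ lies in $E_\theta(U_i)$. Let $\tilde v_z$ be the component of $\tilde v$ in a generalized eigenspace, and let $\lambda=\log|z|$. For a fixed norm on $E_\theta$, the sum
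\begin{equation}\label{bdd}
\sum_{j\le K}\sum_{s\le t}\|u^{m_j(s)-m_i(t+1)}\tilde v_z\|^2
\end{equation}
is bounded independently of $t$. If $\lambda\neq0$ and $\lambda\notin\R_{>0}U_i$, then $\lambda\cdot(\chi_j-\chi_i)>0$ for some $j$. The term with this $j$ and $s=t$ forces $\tilde v_z\to0$. If $\lambda=0$, the shifts act by unimodular scalars on the successive quotients of an invariant flag. Hence the orbit of a non-zero vector of this eigenspace stays away from zero. A non-zero limit point of $\tilde v_z$ would then make arbitrarily many terms of \eqref{bdd} exceed a fixed positive number, which is impossible.

View $\Pi$ as an orthogonal projection on $\ell^2(F\times\Z^{d-2})$, with kernel $\Pi(n,n')$. By Lemma \ref{sup},
\[
|\Pi(n,n')|\le C\mu/|F|,\qquad\sum_{n\in F\times\{0\}}\sum_{n'}|\Pi(n,n')|^2=\mu .
\]
The covariance kernel of $\Pi w$ is at most $C\eta^2a^{-1}|F|\,\Pi$ in the order of positive operators. Hence $\E|(\Pi w)_n|^2\le C\eta^2$, and the first assertion follows.

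By independence, the covariance of $\xi\cdot\Pi w$ is that of $\Pi w$ multiplied entrywise by $\gamma(n-n')$. The Schur product theorem gives
\[
[\Pi(\xi\cdot\Pi w)]^2\le C\eta^2a^{-1}\sum_{n\in F\times\{0\}}\sum_{n'}|\gamma(n-n')|\,|\Pi(n,n')|^2 .
\]
The terms with $|\gamma|\le\eta^2$ contribute at most $\eta^2\mu$ to the double sum. By \eqref{long} there are at most $\eta^2|F|^2$ other terms, each at most $C\mu^2/|F|^2$. As $\mu\le\min(a,D)$ and $\xi$ is bounded, we get $[\Pi(\xi w)]\le C\eta^2$ for large $t$.

Finally,
\[
\phi=w+\xi w+\xi/(2\pi\sqrt{-1})+O(w^2).
\]
Since $w$ is Gaussian, the first assertion gives $[w^2]\le C\eta^2$. Together with $[\Pi\xi]\le\eta^2$ this proves the second assertion.
\end{proof}

\section{Vanishing of entropy}

Throughout this section, $\mathcal P$ denotes a finite partition of $\T$ into arcs whose endpoints are not atoms of $y_0$.

\begin{prop}\label{generic}
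The process $(y_n)$, $n\in\chi_*^\perp\cap\Z^d$, has zero entropy.
\end{prop}

\begin{proof}
Let $\epsilon>0$. We will choose an integer $j_0$ and then $\eta\le\epsilon$, as described below. Then we fix $t_0\geq1$ so large that Proposition \ref{estimate} and Lemma \ref{walls} apply for $t\ge t_0$ and $|m|\ge t_0$. Put
\[
\Omega_t=\{m\in\Z^2:|m|\le t+r_1+5\}.
\]
Every $m\in F_i$ satisfies $m\cdot\chi_i\le r_1+2$. So, increasing $t_0$, we have $F_i(t+1)\subset\Omega_t$ for $t\ge t_0$. Fix $T>t_0$. For each $t_0\le t\le T$ we approximate $\Pi_i$ by a matrix of trigonometric polynomials, in $L^2$ of the spectral measure of $\phi$. The estimator in Proposition \ref{estimate} then has finite range.

We next pass to finite volume. Let $\ell$ be large and $B=\{0,\dots,\ell-1\}^{d-2}$. On the real solutions with period $\ell$ in each of the last $d-2$ variables, consider the quadratic form
\[
Q_t^\ell(w)=\eta^{-2}\sum_{s\le t}\sum_i\frac{a_i}{|F_i|}\sum_{n\in F_i(s)\times B}w_n^2 .
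\]
The Gaussian solution with density proportional to $\exp(-Q_t^\ell/2)$ is stationary along the columns. Its covariances are Riemann sums for those of $w^t$. Each of our finitely many estimates involves finitely many sites, so they remain valid for large $\ell$ after $C$ is increased. From now on $w^t$ denotes this periodic field.

Let $B_t$ be obtained from $B$ by removing a boundary layer of width $Rt$. Here $R$ does not depend on $\ell$, and exceeds the sum of the ranges of all estimators and relations used below. Put
\[
Z_t=(y+w^t)|_{\Omega_t\times B_t},\qquad\mathcal I_t=I(y;Z_t),
\]
where the sum is taken modulo $1$.

For some integer $b_0\ge1$ and all $m\in\Omega_{t_0}$, the element $b_0u^m$ is congruent modulo $\ga$ to a combination of the $g_j$ with coefficients in $\Z[u_3^{\pm1},\dots,u_d^{\pm1}]$. So the $D|B|$ coordinates of $y+w^{t_0}$ with $l\in B$ determine $Z_{t_0}$, up to $b_0$ choices per site. The covariance matrix of the corresponding coordinates of $w^{t_0}$ is bounded below independently of $\ell$. Lifting the coordinates of $y$ to $[0,1)$ and using \eqref{channel}, we get $\mathcal I_{t_0}\le C_0|B|$, with $C_0$ independent of $T$ and $\ell$.

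We pass from $Z_t$ to $Z_{t+1}$ in two steps.

\emph{Reducing the perturbation.} Write $Q^\ell_{t+1}(w)=Q^\ell_t(w)+|\mathcal Sw|^2$, where $\mathcal Sw$ lists the numbers $\eta^{-1}(a_i/|F_i|)^{1/2}w_n$ for $i\le K$ and $n\in F_i(t+1)\times B$. Let $O=\mathcal Sw^t+G$, with $G$ an independent standard Gaussian vector. By Gaussian conditioning, $w^t-\E(w^t\mid O)$ has the law of $w^{t+1}$. It is independent of $y$, and we take it as $w^{t+1}$. Then
\[
Z'=(y+w^{t+1})|_{\Omega_t\times B_t}
\]
is a function of $Z_t$ and $O$. We estimate $\mathcal Sw^t$ from $Z_t$, using the real part of the estimator of Proposition \ref{estimate} when $l\in B_{t+1}$, and zero otherwise. By \eqref{channel}, as $\ell\to\infty$,
\begin{align*}
I(y;Z')-\mathcal I_t\le I(y;O\mid Z_t)&\le C\eta^{-2}\sum_ia_i\eta^4|B|+o(|B|)\\
&\le C\eta^2|B|+o(|B|).
\end{align*}

\emph{Enlarging the region.} Put $\hat y=y+w^{t+1}$, which is a $\T$-valued solution. We reveal the columns over $\Omega_{t+1}\setminus\Omega_t$ in order of increasing $|m|$, shrinking the box each time by the range of the relations used. If $u^m\in\mathcal G(m)$, the new column is already determined.

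Otherwise Lemma \ref{walls} gives $h\in\mathcal H$ with $|m\cdot\bar h|\le|\bar h|^2/2$. There are at most $C$ such $m$ for each $t$, and each lies within distance $C$ of some $m_i(t+2)$. For $n$ in such a column, the earlier columns determine
\[
b\hat y_n\qquad\text{and}\qquad\Phi=\frac1{j_0}\sum_{j=1}^{j_0}\e(\hat y_{n+jh}-\hat y_n).
\]
Proposition \ref{estimate} for $t+1$ and \eqref{local} give $\E|w^{t+1}_{n+jh}|\le C(j_0)\eta$. Hence
\[
\E\big|\e(\hat y_n)\Phi-\kappa\big|\le\E\Big|\frac1{j_0}\sum_{j=1}^{j_0}\e(y_{jh})-\kappa\Big|+C(j_0)\eta .
\]
By mixing, this is as small as we wish if first $j_0$ is large and then $\eta$ is small. There are $b$ points $x\in\T$ with $bx=b\hat y_n$, and at most one of them satisfies $|\e(x)\Phi-\kappa|<|\kappa|/(2b)$. So we can choose $j_0$ and $\eta$ such that, by Fano's inequality, $\hat y_n$ has conditional entropy at most $\epsilon$. Thus $H(Z_{t+1}\mid Z')\le C\epsilon|B|$.

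The two steps together give
\begin{equation}\label{total}
\limsup_{\ell\to\infty}\mathcal I_T/|B|\le C_0+C\epsilon T .
\end{equation}

It remains to compare $y$ with $Z_T$. We have $\E\,Q^\ell_T(w^T)=D|B|$ and $(s,0)\in F_1(s)$. Hence $\sum_{s=0}^T\E|w^T_{(s,0,l)}|^2$ is bounded independently of $T$ and $\ell$. Consider the sites $n$ in $\{0,\dots,T\}\times\{0\}\times B_T$. The mean probability that $y_n$ and $y_n+w^T_n$ lie in different arcs of $\mathcal P$ tends to zero as $T\to\infty$, uniformly in $\ell$. By Fano's inequality, the $\mathcal P$-name of $y$ on these sites has entropy at most $\mathcal I_T+o(T)|B|$. Let $\ell\to\infty$ and then $T\to\infty$. By \eqref{total}, the entropy of $\mathcal P$ under $\chi_*^\perp\cap\Z^d$ is at most $C\epsilon$. Since $\epsilon$ and $\mathcal P$ were arbitrary, the proposition follows.
\end{proof}

We now remove the restriction on the direction.

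\begin{prop}\label{all}
For every subgroup $\Lambda\subset\Z^d$ of rank $d-1$, the process $(y_n)_{n\in\Lambda}$ has zero entropy.
\end{prop}

\begin{proof}
By Lemma \ref{good}, Proposition \ref{generic} applies to a dense set of rational directions $\chi_*$. Choose a simplex $\Delta$ with $0$ in its interior and with the normals of its faces in this set. Let $r\ge1$ bound the lengths of the exponents of $p$ and $q$. Let $\Sigma_L$ be the set of lattice points within distance $3r$ of the boundary of $L\Delta$. By Proposition \ref{generic}, the $\mathcal P$-name of $y$ on $\Sigma_L$ has entropy $o(L^{d-1})$.

Let two solutions have the same name on $\Sigma_L$, and lift their difference to $v:\Z^d\to[-\frac12,\frac12)$. The functions $pv$ and $qv$ are integer-valued. If $\mathcal P$ is fine enough, they vanish within distance $2r$ of the boundary. Writing $\mathbf 1$ for the indicator of $L\Delta$, we get
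\[
q(\mathbf 1\cdot pv)=\mathbf 1\cdot pqv=p(\mathbf 1\cdot qv).
\]
The finitely supported integer-valued functions form a free $R_d$-module of rank one, and $p,q$ are coprime. So one such function $c$ satisfies $\mathbf 1\cdot pv=pc$ and $\mathbf 1\cdot qv=qc$. Its support has radius $O(L)$, since Newton polytopes add under multiplication. Put $v'=\mathbf 1\cdot v-c$. Then $v'\equiv v$ modulo $1$ on $L\Delta$. The functions $pv'$ and $qv'$ are bounded and supported within distance $r$ of the boundary.

The subset of $\T^d$ where $|p|<s$ has measure $O(s^\delta)$ for some $\delta>0$ \cite{L}. Also $|\widehat{v'}|^2\le O(L^d)\|v'\|_2^2$. So for a suitable $s=L^{-O(1)}$, at least half of the $L^2$ mass of $\widehat{v'}$ lies where $|p|\ge s$. Parseval's identity for $pv'$ now gives $\|v'\|_2\le L^{O(1)}$.

Let $\Lambda_L\subset\Lambda\cap\frac12L\Delta$ be a box in $\Lambda$ with side comparable to $L$. By \eqref{elim}, $v'$ satisfies a fixed non-trivial linear recurrence on $\Lambda_L$ when $L$ is large. Hence $v'|_{\Lambda_L}$ lies in a ball of radius $L^{O(1)}$ in a fixed space of dimension $O(L^{d-2})$. This ball is covered by $\exp O(L^{d-2}\log L)$ balls of radius $1/L$.

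Thus a random variable of entropy $o(L^{d-1})$ determines every $y_n$, $n\in\Lambda_L$, to within $1/L$. Fano's inequality completes the proof.
\end{proof}

\section{Rigidity of measures and equivariant maps}

The measurable $\T$-valued functions on a measure-preserving $\Z^d$-system, taken modulo null sets, form an $R_d$-module. All three theorems come from the following statement about it.

\begin{prop}\label{key}
Let $1\le k<d$, and let $\varphi$ be a measurable $\T$-valued function on a mixing $\Z^d$-system. If $\kdim(\varphi)\le k$ and $\int\e(\varphi)\ne0$, then $\varphi$ is $k$-deterministic.
\end{prop}

\begin{proof}
Let $\Lambda$ have rank $k$, and choose $\Gamma\supset\Lambda$ of rank $k+1$. By \eqref{sub}, the annihilator of $\varphi$ in $R_\Gamma$ lies in no principal prime. By prime avoidance, it contains two non-zero elements with no common non-unit factor. Apply Proposition \ref{all} to the translates of $\varphi$ under $\Gamma\cong\Z^{k+1}$.
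\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
A translation preserves $\nu$ if and only if it is annihilated by every character $a$ with $\int\e(a)\,d\nu\ne0$. So these characters generate the dual group of $Y/S$. Each of them is $k$-deterministic by Proposition \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maps}]
Let $M$ and $N$ be the dual modules of $\alpha$ and $\beta$, and let $b\in N$. By Lemma \ref{det}, applied first to $f_*\lambda_X$ and then to $\lambda_X$, the function $b\circ f$ is $(k+1)$-deterministic and $X^{(k+1)}$-invariant. Hence $\e(b\circ f)$ has a non-zero Fourier coefficient at some $a\in M_k$.

The function $b\circ f-a$ is annihilated by $\ann(a)\cap\ann(b)$, so Proposition \ref{key} shows that it is $k$-deterministic. By Lemma \ref{det}, for every $h\in X^{(k)}$,
\[
b\big(f(x+h)-f(x)\big)=a(h)\quad\text{for almost every }x .
\]
This identity determines $a$ modulo $M_{k-1}$. It also shows that $b\mapsto a$ is a module homomorphism $N\to M/M_{k-1}$. Its dual is the required map $\psi$.

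The condition on associated primes says that $M_{k-1}=0$. In that case $f-\psi$ is invariant under all translations, and so it is constant. If a rank $k$ subaction has completely positive entropy, then $M_{k-1}=0$ by Lemma \ref{det}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conj}]
By mixing and zero entropy, $M_0=0$ and $M_{d-1}=M$, and likewise for $N$. So let $1\le k<d$, and let $f$ be a factor map. The previous proof applies to each $b\in N_k$. It gives $a\in M_k$, unique modulo $M_{k-1}$, such that $b\circ f-a$ is $k$-deterministic.

By Lemma \ref{det}, $a\in M_{k-1}$ exactly when $b\circ f$ is $k$-deterministic. Since $f$ preserves measure, this happens exactly when $b\in N_{k-1}$. We obtain an embedding $N_k/N_{k-1}\to M_k/M_{k-1}$. If $f$ is invertible, the embedding given by $f^{-1}$ is its inverse.

Finally, a prime $\gp$ with $\kdim(R_d/\gp)=k$ is associated with $M$ if and only if the localization $(M_k)_\gp=(M_k/M_{k-1})_\gp$ is non-zero. This gives the assertions on associated primes.
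\end{proof}

We record two consequences. Call a module \emph{pure} if $\kdim(R_d/\gp)$ is the same for all its associated primes. An action is \emph{prime} if its dual module is $R_d/\gp$ for a prime $\gp$.

\begin{cor}
Let the dual modules of two mixing zero-entropy algebraic $\Z^d$-actions be direct sums of pure modules. If the actions are measurably conjugate, then they are algebraically conjugate. This applies to all finite or countable products of mixing zero-entropy prime actions.
\end{cor}

\begin{proof}
Such a module $M$ is isomorphic to $\bigoplus_kM_k/M_{k-1}$, so Theorem \ref{conj} applies.
\end{proof}

\begin{cor}
Let $k$, $(Y,\beta)$ and $\nu$ be as in Theorem \ref{measure}.
\begin{enumerate}
\item If some rank $k$ subaction has completely positive entropy for $\nu$, then $\nu$ is a translate of the Haar measure of a closed invariant subgroup.
\item If $\beta$ is prime and some rank $k$ subaction has positive entropy for $\nu$, then $\nu=\lambda_Y$.
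\end{enumerate}
\end{cor}

\begin{proof}
In (1), the image of $\nu$ on $Y/S$ is a point mass. In (2), suppose that $S\ne Y$. Then $\widehat S$ is a proper quotient of $R_d/\gp$, so it has Krull dimension less than $k$. Hence rank $k$ subactions have zero entropy on $S$, as well as on $Y/S$. The system $(Y,\nu)$ is a skew product over $Y/S$ with fibre $S$. By the addition formula \cite[Appendix B]{LSW} its rank $k$ subactions have zero entropy, a contradiction.
\end{proof}

We finish by checking that, for $2\le k<d$, the bound $\kdim(R_d/\gp)\ge k$ in Theorem \ref{maps} cannot be lowered to $k-1$. The construction is that of \cite{B1,BS}. Let $\pi_1=t,\pi_2,\dots,\pi_{d-k+2}$ be distinct irreducible polynomials in $\mathbb F_2[t]$. Send $u_1,\dots,u_d$ to these polynomials and to $k-2$ further indeterminates. The image $M$ of $R_d$ is a domain of Krull dimension $k-1$.

Let $N\subset M\otimes_{\mathbb F_2}M$ be the subring generated by the elements $u^n\otimes u^n$. It is a domain of Krull dimension at most $k$. No $u^n$ with $n\ne0$ equals $1$ in $M$ or in $N$, so both dual actions are mixing. View $\widehat M$ and $\widehat N$ as subgroups of $\mathbb F_2^{\Z^d}$. Coordinatewise multiplication is then an equivariant map $\widehat M\times\widehat M\to\widehat N$, and it is not affine.

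\end{document}
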